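\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\sm}{\setminus}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\vis}{\mathrm{vis}}
\newcommand{\ex}{\mathrm{ex}^*}

\title{The approximate Erd\H os--S\'os theorem for rainbow trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that for every $\eps>0$ and all sufficiently large $k$, every properly edge-coloured graph of average degree at least $(1+\eps)k$ contains a rainbow copy of every tree with $k$ edges. Nothing is assumed about the order of the graph or the degrees of the tree. This determines asymptotically the rainbow Tur\'an number of every large tree.
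\end{abstract}

\section{Introduction}

A subgraph of an edge-coloured graph is \emph{rainbow} if its edges have distinct colours. Keevash, Mubayi, Sudakov and Verstra\"ete~\cite{KMSV} introduced the rainbow Tur\'an number $\ex(n,T)$, the largest number of edges in a properly edge-coloured $n$-vertex graph with no rainbow copy of $T$. We consider the rainbow counterpart of the Erd\H os--S\'os problem.

\begin{problem}\label{prob}
Which average degree forces a properly edge-coloured graph to contain a rainbow copy of every tree with $k$ edges?
\end{problem}

Without colours, any average degree above $k-1$ suffices. This was conjectured by Erd\H os and S\'os, and a proof was found in 2026 by GPT-6 Astra; see~\cite{RS,Wood}. The same bound does not hold for rainbow copies, and the exact value of $\ex(n,T)$ depends on the shape of $T$~\cite{JR,CKS}. Our main result shows that this dependence disappears asymptotically.

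\begin{theorem}[Main result]\label{thm:main}
For every $\eps\in(0,1)$ there is $k_0$ such that for all $k>k_0$, each properly edge-coloured graph of average degree at least $(1+\eps)k$ contains a rainbow copy of each tree with $k$ edges.
\end{theorem}

Disjoint copies of $K_k$ contain no tree with $k$ edges. Hence
\[\ex(n,T)=\left(\tfrac12+o(1)\right)kn\qquad\text{as }k\to\infty\text{ and }n/k\to\infty,\]
uniformly over all trees $T$ with $k$ edges.

The only earlier bound for all trees that we know from the literature is the greedy one, which asks for average degree $4k$ (see~\cite{CKS}). For paths, average degree about $3k$~\cite{JPS}, and then about $18k/7$~\cite{EGM}, was shown to suffice. Much more is known for special host graphs. Complete graphs contain almost spanning rainbow paths~\cite{APS,BMMP}, and Montgomery, Pokrovskiy and Sudakov~\cite{MPS} proved Theorem~\ref{thm:main} for complete graphs and all trees. Buci\'c, Frederickson, M\"uyesser, Pokrovskiy and Yepremyan~\cite{BFMPY} proved it for regular graphs and paths; see also~\cite{Wilson}.

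Our plan comes from the work of Hladk\'y, Koml\'os, Piguet, Simonovits, Stein and Szemer\'edi on the Loebl--Koml\'os--S\'os Conjecture~\cite{LKS}. They separate the dense behaviour of a sparse graph from its expanding behaviour, cut the tree into shrubs, and make room for the shrubs by rearranging a matching along alternating paths. We use this plan, though none of their lemmas. Section~\ref{sec:dec} shows that either random walks in the host graph spread out, or a well-linked subgraph retains almost all the average degree. Section~\ref{sec:hide} develops a method for embedding the deep part of the tree, and Section~\ref{sec:match} contains the matching argument for the shrubs. These are combined in Section~\ref{sec:embed}, which opens with an informal account of the proof. Theorem~\ref{thm:main} is deduced in Section~\ref{sec:final}.

\section{Notation and preliminaries}

\subsection{General notation}

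Asymptotic notation refers to $k\to\infty$. Implicit bounds may depend on all constants chosen before $k$, but not on the graph or the tree. We write $a\ll b$ if $a$ is sufficiently small in terms of $b$ and earlier constants, and we ignore immaterial rounding.

All host graphs are properly edge-coloured. Vertices and colours are together called \emph{elements}, and $\Omega$ is the set of elements. The \emph{footprint} of a step from $u$ to a neighbour $v$ consists of $v$ and the colour of $uv$. Steps from the same vertex have disjoint footprints, and a footprint determines its step. A homomorphism of a rooted tree is a rainbow embedding exactly when its footprints are disjoint and avoid the image of the root.

A graph of order $n$ and average degree $d$ is \emph{balanced} if no subgraph has larger average degree. In such a graph every vertex set $Y$ meets at least $d|Y|/2$ edges, so the minimum degree is at least $d/2$. We let $P$ be the transition matrix of the simple random walk, $P^j_v=P^j(v,\cdot)$, and
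\[\pi(v)=\frac{\deg(v)}{dn},\qquad g(v)=\frac1{\deg(v)},\qquad h_b=\sum_{j<b}P^jg .\]
We write $\pi(f)$ for the mean of $f$; thus $\pi(P^jg)=1/d$. For functions on $\Omega$ we use the scaled inner product $\langle f,f'\rangle=k\sum_zf(z)f'(z)$ and its norm, and we put
\[a_j=\sum_v\pi(v)\|P_v^j\|^2 .\]
If the graph is balanced and $d\ge k$, then $P^j(v,z)\le2/k$ and $\|P^j_v\|^2\le2$ for $j\ge1$.

A \emph{bare path} of a rooted tree is a descending path whose inner vertices have one child each. A tree with $\ell$ leaves is an edge-disjoint union of at most $2\ell$ bare paths. The \emph{$s$-skeleton} of a rooted tree $T$ consists of the root and all vertices with more than $s$ descendants (counting the vertex itself). The components left after its removal are the \emph{shrubs}. If $T$ has at most $k$ edges and $s\le k$, the $s$-skeleton has at most $2k/s$ leaves.

Our random procedures may \emph{abort}. The \emph{law} of an object they produce is the sub-probability measure which ignores outcomes that have already aborted. Expectations are understood in the same way.

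\subsection{Probabilistic tools}

\begin{fact}\label{fact:conc}
Give the elements independent random labels. Let $\nu$ be a measure of mass $O(1)$ on objects $\gamma$, each involving $O(1)$ elements, such that each element is involved in mass $O(1/k)$. Let $W(\gamma)=O(1)$ depend only on the labels of the elements of $\gamma$. Then $\sum_\gamma\nu(\gamma)W(\gamma)$ is within $k^{-1/4}$ of its mean with probability at least $1-\exp(-k^{1/3})$.
\end{fact}
\begin{proof}
The squared effects of the labels sum to $O(1/k)$. Apply the bounded differences inequality~\cite{McD}.
\end{proof}

\begin{fact}\label{fact:pairs}
Map a tree of bounded order step by step from a fixed image of its root, each neighbour being chosen with conditional probability $O(1/k)$. A given element lies in some footprint with probability $O(1/k)$. Two given elements both occur, other than as the footprint of a step from the root, with probability $O(k^{-2})$.
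\end{fact}
\begin{proof}
Each element prescribes a step. If the two elements form one footprint, they also prescribe the end of the preceding step.
\end{proof}

We also need Kahn's fractional version of the Frankl--R\"odl--Pippenger theorem.

\begin{theorem}[\cite{Kahn}]\label{thm:kahn}
For all $r$ and $\zeta>0$ there is $\beta>0$ with the following property. Let $y$ be a fractional matching of total weight $|y|$ in a hypergraph with edges of size at most $r$. If the edges containing any two given vertices have weight at most $\beta$, then there is a matching of size at least $(1-\zeta)|y|$.
\end{theorem}

\section{Decomposing the host graph}\label{sec:dec}

Throughout this section, $G$ is balanced with average degree $d\ge k$, and $X_0,X_1,\dots$ is its stationary random walk. We first show that the sum of $1/\deg$ along a long walk hardly depends on where the walk starts.

\begin{lemma}\label{lem:cost}
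For every $b$ we have $\pi(|h_b-b/d|)\le b^{3/4}/d$.
\end{lemma}
\begin{proof}
Let $A=b^{-1}\sum_{j<b}P^j$, $h=A(dg)$ and $f=Ah$. Both $h$ and $f$ take values in $[0,2]$ and have mean $1$. Applying balancedness to the level sets of $f$ gives $\frac d2\sum_vf(v)\le\sum_{uv\in E(G)}\max\{f(u),f(v)\}$. Since $A$ is self-adjoint with respect to $\pi$,
\[\pi(h^2)=\pi(f\cdot dg)\le\E\max\{f(X_0),f(X_1)\}=1+\tfrac12\E|f(X_0)-f(X_1)| .\]
Moreover, $\E(f(X_0)-f(X_1))^2=2\pi(f(f-Pf))=\frac2b\pi(f(h-P^bh))\le4/b$. So $h=dh_b/b$ has variance at most $b^{-1/2}$.
\end{proof}

The next lemma replaces the distinction between expanding parts and dense spots in~\cite{LKS}. It makes no assumption on the maximum degree.

\begin{lemma}\label{lem:dec}
For all $\eps,\alpha\in(0,1)$ there are $L$ and $\rho>0$ such that for large $k$, if $d\ge(1+\eps)k$, then one of the following holds.
\begin{itemize}
\item[\bf(D1)] $a_L\le\alpha$.
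\item[\bf(D2)] There are a subgraph $H$ of average degree at least $(1+\eps/2)k$, a number $q\le2L+1$, and sets $B(v)\subseteq V(G)$ of size $\rho k$ for $v\in V(H)$, with the following properties. There are at most two different sets $B(v)$, and $B(u)=B(v)$ whenever $H$ has an even $u$--$v$ walk. For each $w\in B(v)\sm\{v\}$, the graph $G$ has $\rho k$ rainbow $v$--$w$ paths of length $q$ which pairwise share only the elements $v$ and $w$.
\end{itemize}
\end{lemma}
\begin{proof}
Choose $r>0$ with $\theta:=35r^2/\alpha\le\eps/100$. Since $P^{b+i}_{X_0}=\E[P^b_{X_i}\mid X_0]$,
\begin{equation}\label{eq:var}
\E\|P^b_{X_i}-P^{b+i}_{X_0}\|^2=a_b-a_{b+i}.
\end{equation}
In particular $a_j$ is non-increasing. Hence $a_b-a_{2b}\le r^4$ for some $b\le L:=2^{\lceil2/r^4\rceil}$. Assume that {\bf(D1)} fails, so that $a_b>\alpha$.

For $i\in\{0,1\}$ put $f_i(u,z)=kP^{b+i}(u,z)^2$ if
\begin{equation}\label{eq:close}
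\|P^{b+i}_u-P^{2b}_z\|\le r\quad\text{and}\quad\|P^{2b}_z\|\ge3r,
\end{equation}
and put $f_i(u,z)=0$ otherwise. Let $uv$ be a uniformly random oriented edge. Then $\E\sum_zf_i(u,z)\le a_b$. We claim that
\begin{equation}\label{eq:min}
\E\sum_z\min\{f_0(u,z),f_1(v,z)\}\ge a_b-35r^2\ge(1-\theta)a_b .
\end{equation}
Indeed, $\E\sum_zk|P^b(u,z)^2-P^{b+1}(v,z)^2|\le3r^2$ by Cauchy--Schwarz and~\eqref{eq:var}. Both instances of~\eqref{eq:close} hold unless $\|P^b_u-P^{2b}_z\|>r/2$, or $\|P^b_u-P^{b+1}_v\|>r/2$, or $\|P^b_u\|<4r$. If $z$ is drawn from $P^b_u$, each of the first two events has probability at most $4r^2$, by~\eqref{eq:var} and reversibility. So the three events contribute at most $8r^2$, $8r^2$ and $16r^2$ to $\E\sum_zkP^b(u,z)^2=a_b$. This proves~\eqref{eq:min}.

Consider the sets $Y_i=\{u:f_i(u,z)>t\}$. Let $e$ count the pairs in $Y_0\times Y_1$ that are edges, and let $\vol$ denote the sum of degrees. Summing over $z$ and integrating over $t>0$, we obtain from~\eqref{eq:min} a choice with $2e\ge(1-\theta)(\vol\,Y_0+\vol\,Y_1)>0$. Any vertex sets $A,A'$ satisfy
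\begin{equation}\label{eq:cupcap}
e(A,A')\le e(A\cup A')+e(A\cap A')\le\tfrac d2(|A|+|A'|).
\end{equation}
For the complements of $Y_0$ and $Y_1$, this reads $\vol\,Y_0+\vol\,Y_1-e\ge\frac d2(|Y_0|+|Y_1|)$. Therefore
\[e\ge(1-2\theta)\tfrac d2(|Y_0|+|Y_1|),\]
and in particular $|Y_0|,|Y_1|\ge k/2$.

Suppose $|Y_0\cap Y_1|\ge\eps k/10$. By the first inequality of~\eqref{eq:cupcap}, one of $G[Y_0\cup Y_1]$ and $G[Y_0\cap Y_1]$ has average degree at least $(1-2\theta)d$. Take it as $H$, and let all $B(v)$ be one subset of $Y_0\cap Y_1$. Otherwise let $H$ be the bipartite graph between $Y_0\sm Y_1$ and $Y_1\sm Y_0$, whose average degree is at least $(1-2\theta)d-\eps k/5$. For $v\in Y_i$ let $B(v)$ be a fixed subset of $Y_{1-i}$.

It remains to link distinct $u\in Y_0$ and $v\in Y_1$ by paths of length $q=2b+1$. By~\eqref{eq:close}, the vectors $P^b_u$ and $P^{b+1}_v$ have norms at least $2r$ and distance at most $2r$, so their inner product is at least $2r^2$. Thus independent walks of lengths $b$ from $u$ and $b+1$ from $v$ end at the same vertex with probability at least $2r^2/k$.

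Let $W$ be a set of forbidden elements other than $u,v$. List $u$, $v$ and all the footprints, except the last footprint of one of the walks. The list has a repetition or meets $W$ with probability at most $2q(|W|+2q+2)/k$. Given the list, the omitted step ends at the right vertex with probability at most $2/k$. If the walks meet and neither of the two possible lists is faulty, they form a rainbow path avoiding $W$: their last edges have different colours because the colouring is proper. Such a path therefore exists whenever $|W|\le2q\rho k$, where $\rho\ll r,1/L$. Now choose the paths one at a time.
\end{proof}

\section{Hiding an embedding in a random set}\label{sec:hide}

Let $\mu_p$ be the law of a random set which contains each element of a given ground set independently with probability $p$. We shall keep the used elements inside such a set, without making the current position depend on it. This was suggested by the proof of the Erd\H os--S\'os theorem through random orderings~\cite{RS,Wood}.

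\subsection{Hiding one block}

\begin{definition}[\bf Spread set, price]
Fix constants $C$ and $\eta$. A random set $\gamma$ of $O(1)$ elements is \emph{$C$-spread} if it is split into a head $\gamma^\circ$ of at most two elements and a tail $\gamma'$ so that, for all $z\ne z'$,
\[\Pb(z\in\gamma^\circ)\le C/k,\qquad\Pb(z\in\gamma)=O(1/k),\qquad\Pb(z\in\gamma',\,z'\in\gamma)=O(k^{-2}).\]
Its \emph{price} is $\lambda=\max_z\Pb(z\in\gamma)+2C/(\eta k)$.
\end{definition}

\begin{lemma}\label{lem:hide}
Let $\gamma$ be $C$-spread with price $\lambda$. Let $p\in[\eta,1-\eta]$, and let $X\sim\mu_p$ be independent of $\gamma$. Each of the following holds outside an event of probability $k^{-10}$.
\begin{enumerate}[(i)]
\item If $p'\ge p+(1-p)\lambda$, then $X\cup\gamma\subseteq X'$ for a suitable coupling of $X\cup\gamma$ with $X'\sim\mu_{p'}$.
\item If $p'\le p-p\lambda$, then $X'\subseteq X\sm\gamma$ for a suitable coupling of $X\sm\gamma$ with $X'\sim\mu_{p'}$.
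\item The conditional law of $\gamma$ given $X\sm\gamma$ is at most $O(1)$ times its law.
\end{enumerate}
\end{lemma}
\begin{proof}
For sets $A,Y$ let $\xi_A(Y)=p^{-|Y|}\mathbf1[Y\subseteq A]$. Call $A$ \emph{good} if $|\E_\gamma\xi_A(\gamma)-1|\le k^{-1/4}$ and
\begin{equation}\label{eq:good}
\E_\gamma[\xi_A(\gamma\sm z);z\in\gamma]\le\Pb(z\in\gamma)+\frac{3C}{2\eta k}\quad\text{for every }z .
\end{equation}
A set with law $\mu_p$ is good with probability $1-o(k^{-10})$. For the first condition this is Fact~\ref{fact:conc}. The second is automatic unless $\Pb(z\in\gamma)>k^{-2}$, which holds for $O(k^2)$ elements. For these, apply Fact~\ref{fact:conc} to $k\Pb(\,\cdot\,;z\in\gamma')$ with weight $\xi_A(\gamma\sm z)$, and to $k\Pb(\,\cdot\,;z\in\gamma^\circ)$ with weight $\xi_A(\gamma')/\eta\ge\xi_A(\gamma\sm z)$.

Now let $A=X\cup\gamma$. Its law has density $\E_\gamma\xi_A(\gamma)=O(1)$ with respect to $\mu_p$, so it too is good with probability $1-o(k^{-10})$. For good $A$, Bayes' formula gives
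\[r_z:=\Pb(z\in\gamma\mid A\sm z)=\frac{\E_\gamma[\xi_A(\gamma\sm z);z\in\gamma]}{\E_\gamma\xi_A(\gamma\sm z)}\le\lambda,\]
as the denominator is $1+o(1)$. Also $\Pb(z\in A\mid A\sm z)=p+(1-p)r_z$.

We couple in the spirit of Holley's criterion~\cite{Holley}. Expose the elements in order, deciding membership in $A$ and in $X'$ by a common uniform random variable. By Jensen's inequality,
\begin{align*}
\Pb(A\not\subseteq X')&\le\sum_z\E\big(\Pb(z\in A\mid A\sm z)-p'\big)_+\le\sum_z\E[r_z;r_z>\lambda]\\
&=\sum_z\Pb(z\in\gamma,\ r_z>\lambda)\le O(1)\,\Pb(A\text{ is not good}).
\end{align*}
This proves (i), and (ii) follows by taking complements. For good $A$, the conditional law of $\gamma$ has bounded density $\xi_A(\gamma)/\E_\gamma\xi_A(\gamma)$. Taking complements gives (iii).
\end{proof}

\subsection{Hiding many blocks}

\begin{definition}[\bf Schedule]
A \emph{schedule} prescribes the laws of finitely-valued \emph{states} $\sigma_0,\dots,\sigma_N$, where $N=O(k)$. Each state $\sigma$ has a set $\vis(\sigma)$ of \emph{visible} elements. For each $i$, one of $\sigma_{i-1},\sigma_i$ is written as a pair $(\sigma,\tau)$, where $\sigma$ has the law of the other one. We require that $\vis(\sigma,\tau)$ is the disjoint union of $\vis(\sigma)$ and a set $\gamma$ which, given $\sigma$, is $C$-spread. Let $\lambda_i=\lambda_i(\sigma)$ be its price. Step $i$ \emph{reveals} $\gamma$ if $\sigma_i$ is the pair, and \emph{forgets} $\gamma$ otherwise.
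\end{definition}

A \emph{run} starts with the law of $\sigma_0$, appends some $\tau$ at each revealing step, and deletes $\tau$ at each forgetting step. The schedule itself does not prevent a revealed set from meeting a forgotten one. The next lemma does.

\begin{lemma}\label{lem:run}
Let $\eta<1/100$. Assign to the steps of a schedule non-negative \emph{nominal prices} $\ell_i=o(1)$. Let $R_i$ be the sum of $\ell_j$ over revealing steps $j\le i$, and let $D_i$ be $R_i$ minus the corresponding sum over forgetting steps. Suppose that
\[R_N\le1-50\eta,\qquad0\le D_i\le\eta\ \text{ for all }i,\qquad\sum_i\E(\lambda_i-\ell_i)_+\le\eta^3/2 .\]
Then there is a run, aborting with probability at most $\eta$, such that
\begin{enumerate}[(i)]
\item $\vis(\sigma_0)$ and all the revealed sets are pairwise disjoint,
\item the law of each state is at most $1+\eta$ times the prescribed one, and
\item given the whole past, each appended $\tau$ has law at most $O(1)$ times its prescribed conditional law.
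\end{enumerate}
\end{lemma}
\begin{proof}
Put $y_i=12\eta+(1+20\eta)R_i\in[12\eta,1-18\eta]$. Let $c_i=y_i+10\eta$ for a revealing step and $c_i=1-y_i+10\eta$ for a forgetting step. Then
\[n_i:=12\eta+\sum_{j\le i}c_j\ell_j=y_i-(1+10\eta)D_i+\sum_{j\le i}y_j(D_j-D_{j-1}).\]
As $y_j$ is non-decreasing, summation by parts bounds the last sum by $\eta$ in absolute value. So $|n_i-y_i|\le3\eta$.

The run carries a level $p_i$ and a set $X_i\subseteq\Omega\sm\vis(\sigma_i)$ containing all forgotten elements. Choose $p_0$ uniformly in $[12\eta,13\eta]$ and $X_0\sim\mu_{p_0}$. Put $p_i=p_{i-1}+c_i\max\{\lambda_i,\ell_i\}$, and abort if $p_i\notin I_i:=[n_i,n_i+\eta+\eta^2]$. Otherwise $p_{i-1}$ and $p_i$ are within $6\eta$ of $y_i$. Hence $p_i-p_{i-1}$ is at least $p_i\lambda_i$ at a revealing step, and at least $(1-p_{i-1})\lambda_i$ at a forgetting step.

Apply Lemma~\ref{lem:hide} on the ground set $\Omega\sm\vis(\sigma)$, where $\sigma$ is the smaller state of the step. To reveal, use the coupling in (ii) with $p=p_i$. Sample $X_i:=X\sm\gamma$ given $X'=X_{i-1}$, and then sample $\tau$ given $X\sm\gamma$. To forget, use the coupling in (i) with $p=p_{i-1}$, and sample $X_i:=X'$ given that $X\cup\gamma=X_{i-1}\cup\gamma$. Abort if an exceptional event of Lemma~\ref{lem:hide} occurs. This ensures (i) and (iii).

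Let $M_i$ be the measure under which $\sigma_i$ has its prescribed law, $p_i$ independently has density $1/\eta$ on $I_i$, and $X_i$ has conditional law $\mu_{p_i}$ on $\Omega\sm\vis(\sigma_i)$. The shift $p_i-p_{i-1}$ depends only on the smaller state, so it preserves Lebesgue measure. Consequently step $i$ maps $M_{i-1}$ to a measure which is at most $M_i$. By induction, the law of $(\sigma_i,p_i,X_i)$ is at most $M_i$. This gives (ii).

It also shows that the exceptional events have total probability $o(1)$. Finally, $p_i$ can leave $I_i$ only when $\sum_{j\le i}(\lambda_j-\ell_j)_+>\eta^2$. By (ii) and Markov's inequality, this has probability at most $(1+\eta)\eta/2$.
\end{proof}

\subsection{A stationary rainbow walk}

Choosing uniformly among unused edges perturbs each step of a walk only slightly, but over many steps the walk may drift far from its stationary law. The next lemma avoids this.

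\begin{lemma}\label{lem:walk}
For all $C$ and $\kappa\in(0,1)$ there is $\delta>0$ such that the following holds for large $k$. Let $J$ have minimum degree at least $k/C$ and stationary law $\pi_J$. There is a time-dependent Markov chain $(v_j,W_j)_{j\le\delta k}$, which may abort and can be started at any vertex $v_0$, such that
\begin{enumerate}[(i)]
\item $v_0v_1\dots$ is a rainbow path in $J$,
\item from any state $(v,W)$, each neighbour is chosen with probability at most $(1+\kappa)/\deg_J(v)$, and
\item if $v_0\sim\pi_J$, then each $v_j$ has law at most $\pi_J$, and the chain aborts with probability at most $k^{-5}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Use Lemma~\ref{lem:hide} with $\eta=\kappa/20$. The footprint of a uniform step from any vertex is $C$-spread, with price at most $\lambda=3C/(\eta k)$. Let $\delta=\eta^2/(6C)$ and $p_j=\eta+2j\lambda\le2\eta$. Choose $W_0\sim\mu_{p_0}$ on $\Omega\sm v_0$.

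From $(v,W)$ at time $j$, reveal the footprint of a uniform step $vw$ as in the preceding proof, raising the level from $p_j$ to $p_j+\lambda$. This gives a set $A\supseteq W$. Given $A$, the step is uniform among those whose footprints avoid $A$. Abort if $A$ meets more than $5\eta\deg_J(v)$ footprints at $v$. Next, forget the footprint of the reverse step $wv$, raising the level to $p_{j+1}$. This gives $W_{j+1}\subseteq\Omega\sm w$. Abort also if a coupling fails.

Properties (i) and (ii) are immediate. For a uniformly random oriented edge $vw$, the vertex $v$ is a uniform neighbour of $w$. So if $v_0\sim\pi_J$, induction shows that $(v_j,W_j)$ has law at most that of $v\sim\pi_J$ together with $W\sim\mu_{p_j}$ on $\Omega\sm v$. Lemma~\ref{lem:hide} and Chernoff's bound now give (iii).
\end{proof}

\section{Rounding a fractional matching}\label{sec:match}

If linearly many shrubs hang from one vertex, the footprints at its image are pairs of large weight, and Theorem~\ref{thm:kahn} does not apply. We deal with these pairs first, by exchanges along short alternating paths. The resulting lemma is close to a theorem of Kahn and Kayll~\cite{KK}, and the exchanges are a local form of swap rounding~\cite{CVZ}.

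\begin{lemma}\label{lem:match}
Fix $r$ and $\eps>0$. Suppose that each of at most $k$ \emph{jobs} $j$ has a measure $y_j$ of mass at most $1$ on its \emph{options}. An option is a set of at most $r$ elements with a distinguished \emph{head}, consisting of a vertex and a colour. Let $y=\sum_jy_j$. Assume that for all $z\neq z'$,
\begin{enumerate}[(i)]
\item the options containing $z$ have $y$-mass at most $1-\eps$, and $y_j$-mass $O(1/k)$ for each $j$, and
\item the options containing $\{z,z'\}$, but not as their head, have $y$-mass $o(1)$.
\end{enumerate}
Then $|y|-o(k)$ jobs can be given pairwise disjoint options.
\end{lemma}
\begin{proof}
Fix $\zeta>0$ and constants $1=\beta_0\gg\beta_1\gg\dots\gg\beta_{\lceil1/\zeta\rceil}$. Let $p_f$ be the mass of options with head $f$. For some consecutive terms $\beta\gg\beta'$, the heads with $\beta'\le p_f<\beta$ carry mass at most $\zeta k$. Discard their options. The \emph{heavy} heads, those with $p_f\ge\beta$, form a bipartite graph $\Gamma$ on $\Omega$ with at most $k/\beta$ edges and maximum degree at most $1/\beta$. Below, $K$ denotes various constants depending only on $r,\eps,\zeta,\beta$.

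\paragraph{Step 1: Matching the heavy heads.}
Let $N=\lceil1/(\zeta\beta)\rceil$, and take $\lfloor Np_f\rfloor$ copies of each edge $f$ of $\Gamma$. By K\"onig's theorem they split into matchings $M_1,\dots,M_N$. Start with $M=M_1$. For $i=2,\dots,N$, consider the alternating paths and cycles of $M\cup M_i$. Delete each of their edges independently with probability $\theta\ll\zeta/N$, and then delete all components with more than $\theta^{-2}$ edges. Independently in each remaining component, keep the $M_i$-edges with probability $1/i$ and the $M$-edges otherwise. The kept edges form the new $M$.

In each round an edge is deleted with conditional probability at most $2\theta$. So each copy ends in $M$ with probability between $(1-2\theta)^N/N$ and $1/N$, and
\[(1-2\zeta)p_f\le\Pb(f\in M)\le p_f .\]
The construction is local. There is $R=R(\beta,\zeta)$ such that the behaviours of $M$ at sets of pairwise $\Gamma$-distance more than $R$ are independent.

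\paragraph{Step 2: Reweighting the options.}
Discard each option having two elements within distance $R$ that do not form its heavy head. Each such pair accounts for mass at most $2\beta'$, so we lose at most $K\beta'k$. The \emph{units} of an option are its job, its head if that is heavy, and its other elements. Define
\[w_j=1,\qquad w_f=\frac{\mathbf1[f\in M]}{p_f},\qquad w_z=\frac{\mathbf1[z\notin V(M)]}{\Pb(z\notin V(M))}.\]
The last denominator is at least $1-\sum_{f\in E(\Gamma),\,f\ni z}p_f\ge\eps$. Multiply the mass of each option by the weights of its units, obtaining $y'$. These weights are independent, so $\E|y'|\ge|y|-4\zeta k$.

Let $y(a)$ be the mass of remaining options with unit $a$. By (i), $y(a)w_a\le1$ always. Write $y'(a)=w_aY_a$, where $Y_a$ is the sum in which the factor $w_a$ is omitted. Then $\E Y_a\le y(a)$. Two terms of $Y_a$ are independent unless they have units other than $a$ within distance $R$. Among options with unit $a$, those having a given element in another unit have mass at most $2\beta'$. Hence $\mathrm{Var}\,Y_a\le K\beta'$.

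Only units with $y(a)\ge1/K$ can have $y'(a)>1$, and there are at most $Kk$ of them. Therefore $\E\sum_a(y'(a)-1)_+\le K\sqrt{\beta'}k\le\zeta k$. For some $M$, removing these excesses leaves a fractional matching on the units of weight at least $|y|-5\zeta k$, in which every pair has weight at most $K\beta'$. Units of positive weight are disjoint as sets of elements. Theorem~\ref{thm:kahn} thus provides disjoint options for $|y|-6\zeta k$ jobs. As $\zeta$ was arbitrary, the lemma follows.
\end{proof}

\section{Embedding the tree}\label{sec:embed}

This section is devoted to the following lemma.

\begin{lemma}\label{lem:embed}
For every $\eps\in(0,1)$ there is $\alpha>0$ such that for all $L,s_0$ and all large $k$ the following holds. Let $G$ be balanced with average degree $d\ge(1+\eps)k$, and let $T$ be a rooted tree with at most $k$ edges. Suppose that
\begin{itemize}
\item[\bf(E1)] $a_L\le\alpha$, or
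\item[\bf(E2)] the $s_0$-skeleton of $T$ has at most $\alpha k$ vertices.
\end{itemize}
Then $G$ contains a rainbow copy of $T$.
\end{lemma}

\subsection{Intuition behind Lemma~\ref{lem:embed}}

A uniform step from $v$ uses a given element with probability at most $1/\deg(v)$. If $T$ is mapped by a stationary random walk, these costs sum in expectation to at most $k/d<1$. So there is enough room fractionally, and our task is to remove collisions without disturbing the stationary law. We give each part of $T$ a random slice of the elements, with density slightly above its cost. Lemma~\ref{lem:run} embeds the skeleton, and Lemma~\ref{lem:match} embeds the shrubs.

Large stars need separate treatment. A slice of density $t$ contains only a fraction $t^2$ of the footprints at a vertex, whereas a star may need a fraction $t$. We therefore let such a star take its colours from its slice but its vertices from almost anywhere. This is possible if the skeleton occupies little of the neighbourhood of its centre. Conditions {\bf(E1)} and {\bf(E2)} are used only to guarantee this.

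\subsection{Slicing the host graph}

Let $G$ be as in Lemma~\ref{lem:embed}. Let $t_0,t_1,\dots$ sum to $1$ and be bounded below by a positive constant. We shall choose a partition $\Omega=\bigcup Z_i$ and vertex sets $V_i\subseteq Z_i$. For an index set $A$, let $t_A$, $Z_A$ and $V_A$ be the corresponding sum and unions.

A \emph{$Q_{A,B}$-step} from $v$ is uniform among the edges at $v$ with other end in $V_A$ and colour in $Z_B$. It is \emph{defined} if there are at least $t_At_B\deg(v)/3$ such edges; otherwise we put $Q_{A,B}(v,\cdot)=0$. Let $G_i$ be the graph on $V_i$ formed by the colours in $Z_i$, and let $\pi_i$ be its degree-proportional law.

One index $S$ is distinguished. Put $\xi_z=\mathbf1[z\in Z_S]/t_S$. If $\{z,z'\}$ is the footprint of a step from $v$, let $\chi_v(z)=g(v)\xi_z(\xi_{z'}-1)$. For all other $z$ let $\chi_v(z)=0$.

\begin{lemma}\label{lem:slice}
Given a constant $j_0$ and boundedly many bounded functions $f$ on $V(G)$, we can choose the sets $Z_i,V_i$ and a bounded function $\omega\ge0$ with $\pi(\omega)=o(1)$ so that the following hold.
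\begin{enumerate}[(a)]
\item $Q_{j,l}$ is defined on $V_i$ if $i<j$ or $i=j=l$.
\item On $V_i$, the laws $\pi_i$ and $\pi$ are within a constant factor. Further, $\pi_i(f)=\pi(f)+o(1)$ for the given functions. In the cases of (a), $\pi_iQ_{j,l}$ is within $o(1)$ of $\pi_j$ in total variation.
\item $Q_{A,B}$ is defined at $v$ if $\omega(v)<1$, and always $Q_{A,B}(v,w)\le g(v)/(t_At_B)+\omega(v)/k$.
\item Take $2\le j\le j_0$ steps of prescribed types from $v$, the last of type $Q_{A,B}$. The probability of obtaining a rainbow path with $z$ in its last footprint is at most $p/t+\omega(v)/k$. Here $p\le P^{j-1}g(v)$ is the probability that the $j$th footprint of the simple walk contains $z$, while $t=t_A$ if $z$ is a vertex and $t=t_B$ otherwise.
\item $\|P^j_v\mathbf1_{Z_i}\|^2\le t_i\|P^j_v\|^2+\omega(v)$ for $1\le j\le j_0$.
\item If $w,w'$ are independent uniform neighbours of $u\sim\pi$, then $\E\langle\chi_w,\chi_{w'}\rangle^2=o(1)$.
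\end{enumerate}
\end{lemma}
\begin{proof}
Put each element independently into $Z_i$ with probability $t_i$. We say \emph{most} vertices for a set of $\pi$-measure $1-o(1)$. By Markov's inequality, a property which each vertex has with probability $1-o(1)$ is, with probability $1-o(1)$, shared by most vertices. In particular, most $v$ are \emph{typical}: for all $j,l$ they have $(1+o(1))t_jt_l\deg(v)$ edges into $Z_j$ with colour in $Z_l$.

We construct the $V_i$ for decreasing $i$, so that most vertices lie in their union. Let $D_0$ consist of the vertices of $Z_i$ that are not typical or at which some $Q_{j,l}$ with $j>i$ is undefined. By induction $\pi(D_0)=o(1)$. From the other vertices of $Z_i$, repeatedly remove a vertex $v$ with fewer than $t_i^2\deg(v)/3$ edges of colour in $Z_i$ to the remaining ones. Let $D$ be the removed set and $V_i$ the remainder. An edge at $D$ with ends and colour in $Z_i$ either meets $D_0$ or was present when its first end was removed. Hence
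\[(1-o(1))t_i^2\pi(D)\le\pi(D_0)+\tfrac23t_i^2\pi(D),\]
so $\pi(D)=o(1)$. This gives (a).

Most vertices are now \emph{regular}, meaning typical with $V_j$ in place of $Z_j$. Thus $\pi_i$ is within $o(1)$ of $\pi\mathbf1_{Z_i}/t_i$ in total variation. Under $\pi_iQ_{j,l}$, all but $o(1)$ of the mass travels along edges carrying $(1+o(1))/(dnt_it_jt_l)$ each, and a regular $w\in V_j$ has $(1+o(1))t_it_l\deg(w)$ incoming edges. Together with (a) and Fact~\ref{fact:conc}, applied to $\pi$ on single vertices, this gives (b).

For (d), first consider walks through regular vertices. Such a walk has probability at most $1+o(1)$ times its probability under $P$, multiplied by one factor for each element of its footprints. This factor is the indicator that the element lies in the required slices, divided by their density. The factor of $z$ is at most $1/t$, and on a rainbow path the product of the others has mean $1$. Apply Fact~\ref{fact:conc} to $k$ times the law of the simple walk, restricted to rainbow paths with $z$ in the last footprint; its hypothesis follows from Fact~\ref{fact:pairs}. We obtain the bound $p/t+o(1/k)$. Only $O(k^2)$ elements have $p>k^{-2}$, so for most $v$ this holds for all $z$. The remaining walks contribute $O(1/k)$ times the probability that the simple walk meets an irregular vertex within $j_0$ steps, and this probability has $\pi$-mean $o(1)$.

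Fact~\ref{fact:conc} also gives (e), with error $o(1)$, for most $v$, and (c) is clear for regular $v$. Let $\omega$ be the sum of these errors, plus a large constant at the exceptional vertices.

Finally, if $w\ne w'$, each term of $\langle\chi_w,\chi_{w'}\rangle$ equals $kg(w)g(w')\xi_z^2(\xi_{z'}-1)(\xi_{z''}-1)$ with $z'\ne z''$, and so has mean zero. There are at most $2\min\{\deg(w),\deg(w')\}$ terms, and each element occurs in at most three. As $\Pb(w=w')\le2/k$, Fact~\ref{fact:conc} and Markov's inequality give (f).
\end{proof}

\subsection{Finding the embedding}

\begin{proof}[Proof of Lemma~\ref{lem:embed}]
The proof has six steps. References (a)--(f) are to Lemma~\ref{lem:slice}.

\paragraph{Step 1: Choosing constants and cutting the tree.}
Choose $\alpha\ll\eta\ll\eps$ and put $C=12/\eta^2$. We may assume $L\ge2$. Choose $b\gg L,1/\alpha$. Put $\kappa=\eta/(2b)$, and let $\delta\le\eta^2/4$ be given by Lemma~\ref{lem:walk}. Then choose $s\gg b,s_0$ and $\beta\ll1/s$.

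From now on, the skeleton is the $s$-skeleton. Let $n_x$ be the number of shrubs attached to its vertex $x$. Call $x$ \emph{big} if $n_x\ge\beta k$, and \emph{small} otherwise. The \emph{trunk} is the least subtree containing the root, the big vertices, and the vertices with more than $\delta k$ descendants. The rest of the skeleton is a forest $F$ whose trees have at most $\delta k$ vertices.

The trunk is a union of bare paths without big inner vertices, and their number is bounded in terms of $\beta$ and $\delta$. Choose $M\gg1/\beta,1/\delta$, put $\eta_1=\eta/(2M)$, and choose $b_1\gg M$. In each of these paths of length at least $2L+2+b_1$, select a \emph{segment}: a subpath whose length is a positive multiple of $b_1$, at distance between $L+1$ and $L+b_1$ from each end. Removing the segments from the trunk leaves components of bounded order, the \emph{knots}. A big vertex has distance at least $L$ from every vertex of its knot that is adjacent to a segment.

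Number the knots and segments $1,\dots,m$, where $m\le M$, so that numbers increase away from the root. Let $k_i$ be their orders, and let $k_F$ and $k_S$ count the vertices in $F$ and in the shrubs. Apply Lemma~\ref{lem:slice} with indices $0<1<\dots<m<F<S<R$ and
\[t_0=t_R=\eta,\qquad t_i=(1+\tfrac\eps2)\frac{k_i}d+\frac\eta M,\qquad t_F=(1+\tfrac\eps2)\frac{k_F}d+\eta,\qquad t_S\ge(1+\tfrac\eps2)\frac{k_S}d+\eta .\]
These can sum to $1$ because $d\ge(1+\eps)k$. Take $j_0$ larger than $b_1$, $s$ and the orders of the knots. The prescribed functions are $kP^jg$, $k|h_j-j/d|$ and $\|P_v^{j+1}\|^2$ for $0\le j\le j_0$.

Call a law $\nu$ on $V_i$ \emph{$\theta$-fair} if $\nu=O(\pi_i)$ and $\sum_v(\nu(v)-\theta\pi_i(v))_+=o(1)$. By (b), the steps in (a) preserve $\theta$-fairness.

We shall use one estimate twice. Suppose a random rainbow path of length $\ell\le j_0$ from $v\in V_i$ has law at most $\theta$ times that of the simple walk in $G_i$. Let $\gamma$ be the union of its footprints, with the first footprint as head. By Fact~\ref{fact:pairs}, $\gamma$ is $(6\theta/t_i^2)$-spread, and by (d),
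\begin{equation}\label{eq:price}
\max_z\Pb(z\in\gamma)\le\theta\Big(\frac{h_\ell(v)}{t_i}+\frac{\ell\omega(v)+6/t_i^2}k\Big).
\end{equation}

\paragraph{Step 2: Embedding the trunk.}
We construct a random embedding $\phi$. The image of the root has law $\pi_1$. The top vertex of each later part $i$ is placed by a $Q_{i,0}$-step from the image of its parent. The rest of the part is placed in $G_i$, using fresh randomness, in a way that depends only on the image of its top vertex. For a knot we use independent $Q_{i,i}$-steps.

For a segment, consider the stationary walk of length $b_1$ in $G_i$, conditioned to be a rainbow path. From every starting vertex, the condition holds with probability $1-O(1/k)$. So this law is invariant under reversal, and each of its vertices has law $(1+o(1))\pi_i$. Form a schedule whose states are alternately a single vertex and such a path, with all their elements visible. We reveal a path from the current vertex, forget everything but its last vertex, and repeat until the segment is exhausted.

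Use $\eta_1$ in place of $\eta$, spread constant $7(M/\eta)^2$, and nominal prices $b_1/(t_id)$. Then $R_N\le1/(1+\eps/2)$ and $D_j=o(1)$. By~\eqref{eq:price}, (b) and Lemma~\ref{lem:cost}, each step has expected excess price at most $K b_1^{3/4}/k$, where $K$ depends only on $M$ and $\eta$. There are at most $2k/b_1$ steps, so Lemma~\ref{lem:run} applies. We use its run, conditioned on the actual first vertex. If that vertex has a $\theta$-fair law, then all vertices of the segment have $\theta(1+\eta_1)$-fair laws, and the run aborts with probability at most $\theta\eta_1+o(1)$.

We abort if an element is repeated within a knot or among the edges between parts, which has probability $O(1/k)$. Altogether, the trunk receives a rainbow embedding except with probability $\eta$, and each of its vertices has a $(1+\eta)$-fair law.

\paragraph{Step 3: Embedding the rest of the skeleton.}
Given the trunk, define an \emph{ideal} map of $F$. Each root of $F$ is placed by a $Q_{F,0}$-step, conditioned to avoid the $O(1)$ colours of $Z_0$ used in the trunk. From there we follow the chain of Lemma~\ref{lem:walk} in $G_F$. The children of a vertex receive independent chain states, given the state of their parent. Thus each descending path is mapped to a rainbow path. Averaged over the trunk, each vertex has a $(1+\eta)$-fair law, and the chain aborts on the way to it with probability $O(k^{-5})$.

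Partition the edges from vertices of $F$ to their parents into \emph{long blocks}, which are bare paths of $F$ of length $b$, and at most $5bk/s$ single edges, the \emph{short blocks}. Traverse the blocks depth-first. A state lists the ideal chain states on the blocks from the trunk to the current position, and the footprints of these blocks are visible. We reveal a block on descending it and forget it on returning. A block on or above which the chain has aborted contributes the empty set. This is a schedule with spread constant $C$.

Give long blocks the nominal price $(1+\eta)b/(t_Fd)$ and short blocks the nominal price $0$. Then $R_N\le(1+\eta)/(1+\eps/2)\le1-50\eta$ and $0\le D_j\le2\delta/\eta\le\eta$. Estimate~\eqref{eq:price} applies to long blocks with $\theta=1+\eta\ge(1+\kappa)^b$. By fairness and Lemma~\ref{lem:cost}, the total expected excess, averaged over the trunk, is at most
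\[K(b^{-1/4}+b/s)+o(1)\le\eta^4/2,\]
where now $K$ depends only on $\eta$. Hence, except with probability $\eta$, the trunk is such that Lemma~\ref{lem:run} applies. We then use its run to embed $F$. We abort if the lemma does not apply, or if the run or one of its chain states aborts.

The whole skeleton is now embedded except with probability $4\eta$, and each of its vertices has a $(1+3\eta)$-fair law. Let $U$ be the set of vertices used.

\paragraph{Step 4: Two properties of the skeleton.}
The first claim says that the small vertices do not collectively favour any elements of $Z_S$.

\begin{claim}\label{cl:small}
Let $\Phi=\sum_{x\text{ small}}n_x\chi_{\phi(x)}$. Then $\E\sum_z\Phi(z)^2\le5\beta k/\eta^4$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{cl:small}]
Expand $\sum_z\Phi(z)^2=k^{-1}\|\Phi\|^2$. As $\|\chi_v\|^2\le4/\eta^4$, the diagonal terms contribute at most $4\beta k/\eta^4$. Suppose that $x$ is embedded before $y$, and let $y^-$ be the parent of $y$. Given the past, the step or path containing $y$ has law at most $O(1)$ times that of a simple walk in $G$, by Lemma~\ref{lem:run}(iii). Its starting vertex has law $O(\pi)$. So $(\phi(x),\phi(y^-),\phi(y))$ has law at most $\nu(v,u)P(u,w)$, for a measure $\nu$ whose second marginal is $O(\pi)$. For independent uniform neighbours $w,w'$ of $u$, Cauchy--Schwarz gives
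\[\big(\E_w|\langle\chi_v,\chi_w\rangle|\big)^2\le\langle\chi_v\otimes\chi_v,\E_w\chi_w\otimes\chi_w\rangle\le\|\chi_v\|^2\big(\E_{w,w'}\langle\chi_w,\chi_{w'}\rangle^2\big)^{1/2}.\]
By (f), $\E|\langle\chi_{\phi(x)},\chi_{\phi(y)}\rangle|=o(1)$ uniformly in $x,y$. So the other terms contribute $o(k)$.
\end{proof}

Let $Q^*=Q_{A,S}$, where $A$ consists of all indices except $R$. Note that $Q^*(v,w)\le C/k$.

\begin{claim}\label{cl:big}
Every big vertex $x$ satisfies $\E\,Q^*(\phi(x),U)\le\eta^6$.
\end{claim}
\begin{proof}[Proof of Claim~\ref{cl:big}]
Under {\bf(E2)} we have $|U|\le\alpha k$, and we are done. Assume {\bf(E1)}. The knots, and the vertices of $F$ at distance less than $L$ from the root of their tree, contribute at most $2CL/s+o(1)$.

Let $y$ be any other vertex of $F$. Given the trunk, $\phi(y)$ has law at most $1+\eta$ times the ideal one. In the ideal map, condition on the state of the $L$th ancestor of $y$, placed at $u$. By (d), $y$ is then placed at $z$ with probability at most $(1+\eta)(P^L(u,z)/\eta+\omega(u)/k)$. Further,
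\[\sum_zQ^*(\phi(x),z)P^L(u,z)\le\sqrt C\,\|P^L_u\|/k .\]
Since $u$ has a fair law, all these vertices $y$ together contribute at most $4\sqrt{C\alpha}/\eta+o(1)$.

Finally, let $U_j\subseteq Z_j$ be the image of a segment $j$. Let $x$ lie in knot $i$, and let $y$ be the vertex of this knot closest to the segment. Its distance $\ell$ from $x$ is at least $L$. Disregarding aborts caused elsewhere, $U_j$ is conditionally independent of the image of the knot given $\phi(y)$. Apart from mass $o(1)$, the law of that image is at most twice the law of the stationary tree-indexed walk in $G_i$. By reversibility, the latter can be generated from $\phi(y)=u\sim\pi_i$. The walk from $u$ to $\phi(x)$, followed by a $Q^*$-step, fails to be a rainbow path with probability $O(1/k)$. So (d) gives
\[\E\,Q^*(\phi(x),U_j)\le3\,\E_{u\sim\pi_i}\max_{W\subseteq Z_j,\ |W|\le k_j}P^{\ell+1}(u,W)+o(1)\le3\sqrt{\alpha t_jk_j/k}+o(1).\]
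The last inequality uses Cauchy--Schwarz, (e), (b) and $a_{\ell+1}\le\alpha$. The sum over $j$ is at most $4\sqrt\alpha$, again by Cauchy--Schwarz. The claim follows from $\alpha\ll\eta$ and the choice of $s$.
\end{proof}

\paragraph{Step 5: Fixing the skeleton.}
Call a big vertex $x$ \emph{blocked} if $Q^*$ is undefined at $\phi(x)$ or $Q^*(\phi(x),U)>\eta$. By (c) and Claim~\ref{cl:big}, this has probability at most $2\eta^5$.

For a vertex $y$ of a shrub, let $v_y$ be the image of the vertex to which the shrub is attached, and let $j(y)\ge1$ be the distance from $y$ to that vertex. Put
\[\Lambda=(1-\eta)^{-2}\sum_y\Big(\frac{P^{j(y)-1}g(v_y)}{t_S}+\frac{\omega(v_y)}k\Big).\]
Fairness and (b) give $\E\Lambda\le(1+6\eta)k_S/(t_Sd)+o(1)\le1-\eps/4$. So the probability that the skeleton is embedded and $\Lambda>1-\eps/8$ is at most $1-\eps/8$. Since $6\eta<\eps/8$, Markov's inequality allows us to fix an embedding of the skeleton such that
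\begin{equation}\label{eq:fixed}
\Lambda\le1-\eps/8,\qquad\sum_z\Phi(z)^2\le5\beta k/\eta^5,
\end{equation}
and the shrubs at blocked vertices have at most $\eta^3k$ vertices in total.

\paragraph{Step 6: Embedding the shrubs.}
Each shrub not attached to a blocked vertex is a job, and we map it at random. The first step has type $Q_{S,S}$ at a small vertex. At a big vertex it has type $Q^*$ and is conditioned to avoid $U$. All later steps have type $Q_{S,S}$; they are defined by (a). Discard outcomes with a repeated element, which have probability $O(1/k)$. The unions of the footprints are the options, with the first footprint as head.

By (c), the first footprint from a small vertex placed at $v$ contains $z$ with probability at most $g(v)/t_S+\chi_v(z)+\omega(v)/k$. Bounding the other steps by (c) and (d), we see that the options containing $z$ have mass at most $\Lambda+\Phi(z)$. For each $z$, remove mass $(\Phi(z)-\eta)_+\le\Phi(z)^2/\eta$ from these options, or all their mass if it is smaller. By~\eqref{eq:fixed} we lose at most $5\beta k/\eta^6$, and each element is left with mass at most $1-\eps/10$.

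The other hypotheses of Lemma~\ref{lem:match} follow from Fact~\ref{fact:pairs}. So all but $5\beta k/\eta^6+o(k)$ jobs receive disjoint options. These avoid $Z_R$ and all elements of the skeleton. As $\beta\ll1/s$, at most $2\eta^3k$ vertices of $T$ remain, including those in shrubs at blocked vertices. By (a), every vertex of every $V_i$ has at least $\eta^2k/6$ edges into $V_R$ with colour in $Z_R$. We embed the remaining vertices greedily along such edges.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:final}

Passing to a densest subgraph, we may assume that $G$ is balanced. Let $\alpha$ be given by Lemma~\ref{lem:embed} for $\eps/4$, and apply Lemma~\ref{lem:dec} with $\eps$ and $\alpha$. In case {\bf(D1)} we are done by {\bf(E1)}. So let $H$, $q$, $\rho$ and $B(\cdot)$ be as in {\bf(D2)}. Put $\zeta=\eps/20$, and choose $\rho'\ll\rho,\zeta,1/q$, a multiple $M\gg1/\rho',1/\alpha$ of $2q$, and $s_0\gg M$.

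\paragraph{Step 1: Shortening the tree.}
Root $T$, and split its $s_0$-skeleton into at most $4k/s_0$ bare paths. Cut each into intervals of length $M$ and a shorter remainder. Divide each interval into paths of length $2q$, and select the one whose inner vertices, together with their shrubs, have the fewest vertices. Call it a \emph{connector}. There are at most $k/M$ connectors. Delete their inner vertices and the shrubs of those vertices, at most $2q(k+1)/M$ vertices in all. Join the lower end of each connector to the root by a new path of length $1$ or $2$, preserving the parity of its depth. The resulting tree $T'$ has at most $k$ edges, and the ends of each connector have even distance in it.

The $s_0$-skeleton of $T'$ consists of at most $k/M$ new vertices and some vertices of the old skeleton. A component between consecutive connectors of one bare path has at most $2M$ old skeleton vertices, and it contributes only if its order exceeds $s_0$. Apart from these components, at most $4M$ vertices of each bare path survive. Hence the $s_0$-skeleton of $T'$ has at most $1+k/M+20Mk/s_0\le\alpha k$ vertices.

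\paragraph{Step 2: Reserving elements.}
At each vertex of $G$ select $k/2$ incident edges. Let $Z$ contain each element independently with probability $\zeta$. Call $v\in V(H)$ \emph{good} if
\begin{enumerate}[(i)]
\item for each $w\in B(v)\sm\{v\}$, at least $\rho'k$ of the $v$--$w$ paths from {\bf(D2)} have all their colours and inner vertices in $Z$, and
\item each vertex reachable from the paths that {\bf(D2)} provides for $v$, in at most $s_0$ steps along selected edges, has at least $\rho'k$ selected edges with footprint in $Z$.
\end{enumerate}
These are $k^{O(1)}$ conditions, so by Chernoff's bound each $v$ is good with probability $1-o(1)$. Let $H'$ be formed by the edges of $H$ whose ends are good and whose ends and colour avoid $Z$. Then $\E\,e(H')\ge(1-3\zeta-o(1))e(H)$. We can thus fix $Z$ so that $H'$ has average degree at least $(1+\eps/4)k$ and each set $B(v)$ has at least $\rho'k$ vertices in $Z$.

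\paragraph{Step 3: Restoring the connectors.}
By Lemma~\ref{lem:embed} with {\bf(E2)}, a densest subgraph of $H'$ contains a rainbow copy of $T'$. Discard the new paths. The images $u,v$ of the ends of a connector satisfy $B(u)=B(v)$. Choose an unused $w\in B(u)\cap Z$, and join it to $u$ and to $v$ by paths from (i) that avoid each other and all elements used so far. Once all connectors are in place, embed their shrubs greedily using (ii). The whole step uses at most $10qk/M<\rho'k/2$ elements of $Z$, and each of them excludes at most one candidate at any choice. So all choices can be made, and we obtain a rainbow copy of $T$.\qed

\end{document}
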